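\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{defi}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\G}{\Gamma}
\newcommand{\De}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\spt}{\operatorname{spt}}
\subjclass{53A10, 35J57, 49Q05.}

\begin{document}
\title[Generic non-solvability]{Generic non-solvability of the Dirichlet problem for minimal graphs of higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Om\subset\R^n$ be a bounded $C^2$ domain. For $n\ge3$ and $m\ge2$ we prove that the boundary values of minimal graphs $f:\Om\to\R^m$ are nowhere dense in $C^0$, and in each little H\"older space of exponent less than 1. The exponent is sharp: all data with small Lipschitz constant are attained by an area-minimizing graph.
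\end{abstract}
\maketitle

\section{Introduction}

A classical theorem of Rad\'o states that over a bounded convex plane domain every continuous boundary datum is attained by a minimal graph. It holds in any codimension (see \cite{o}, \S 7). Jenkins and Serrin \cite{j-s} obtained the same conclusion in any dimension, for graphs of codimension one over mean convex domains. It is natural to ask how much of this survives when both the dimension and the codimension are raised.

Let then $\Om\subset\R^n$ be a bounded domain with $C^2$ boundary, and let $\varphi\in C^0(\p\Om,\R^m)$. The Dirichlet problem for the minimal surface system is
\begin{equation}\label{dp}
g^{ij}\p_i\p_jf=0\ \text{ in }\Om,\qquad f=\varphi\ \text{ on }\p\Om,
\end{equation}
where $g_{ij}=\delta_{ij}+\langle\p_if,\p_jf\rangle$. By a \emph{solution} we mean a map $f\in C^0(\bar\Om,\R^m)$ with boundary values $\varphi$ which is locally Lipschitz in $\Om$ and whose graph is stationary in $\Om\times\R^m$. This includes all solutions in $C^0(\bar\Om)\cap C^2(\Om)$. We assume neither stability nor finite area. If a solution exists, $\varphi$ is called \emph{solvable}.

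Lawson and Osserman \cite{l-o} discovered that large multiples of a homotopically nontrivial map $S^{n-1}\to S^{m-1}$, $n>m$, are not solvable on the ball. Their argument needs $n\ge4$, $m\ge3$ and large data; see \cite{x-y-z} for further examples of this kind. Ding, Jost and Xin \cite{d-j-x} found non-solvable data in codimension 2 on certain domains that are only mean convex. The work closest to ours is that of Mooney and Savin \cite{m-s}. They showed that already for $n=3$ and $m=2$, limits of area-minimizing sequences of graphs can contain vertical pieces. In the positive direction, Wang \cite{wa} and Ding, Jost and Xin \cite{d-j-x} solved (\ref{dp}) under smallness conditions that involve two derivatives of $\varphi$.

To our knowledge these results leave open whether non-solvability is the exception or the rule, and in which norms small data are solvable. In particular, they do not decide whether small oscillation is enough on a ball. We answer these questions in all dimensions and codimensions.

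Our results may be compared with the paper of Jost, Xin and Yang \cite{j-x-y}. There, graphs are studied through the positivity of the $w$-function, the Jacobian of the projection to $\R^n$. The key fact is that $\log w$ is superharmonic when the Gauss map has rank at most 2. This covers $n=2$, and superharmonicity is classical for $m=1$. These are precisely the two cases in which (\ref{dp}) is always solvable on convex domains. Our examples begin just beyond them. For $n=3$ we force a solution to follow a slowly varying family of vertical cylinders with Gauss map of rank 2. The term in $\De w$ that is absorbed in \cite{j-x-y} can then be viewed as a source that drives $w$ through zero. Our proof uses explicit subharmonic functions, so that no regularity of the solution is needed.

Denote by $h^\alpha$ the closure of the Lipschitz maps in $C^{0,\alpha}(\p\Om,\R^m)$. The main results are the following.

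\begin{thm}\label{t1}
Let $n\ge3$ and $m\ge2$. Then the solvable data are nowhere dense in $C^0(\p\Om,\R^m)$. They are also nowhere dense in $h^\alpha$ for $0<\alpha<1$, and in $W^{1,p}(\p\Om,\R^m)$ for $n-1<p<\infty$.
\end{thm}

\begin{thm}\label{t2}
Let $n\ge3$ and $m\ge2$. There is a constant $L=L(\Om,m)$ such that for every $\ep>0$ some polynomial map $\varphi$ with
$$\max_{\p\Om}|\varphi|<\ep,\qquad \Lip(\varphi|_{\p\Om})\le L$$
is not solvable.
\end{thm}

The restrictions $\alpha<1$ and $p<\infty$ cannot be removed, since we also have

\begin{thm}\label{t3}
Let $n\ge2$ and $m\ge1$. There is $\ep_0=\ep_0(\Om,m)>0$ such that every $\varphi$ with $\Lip\varphi\le\ep_0$ is solvable. The solution can be chosen smooth in $\Om$, with an area-minimizing graph.
\end{thm}

No convexity of $\Om$ is assumed in these theorems. For $m=1$, Theorem \ref{t3} is contained in the work of Williams \cite{wi}.

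In \S 2 we collect the formulas for $w$ and a maximum principle. In \S 3 we construct the boundary data and estimate the height of any minimal set spanning them. Theorems \ref{t1} and \ref{t2} are deduced in \S 4, and Theorem \ref{t3} is proved in \S 5. The last section relates the construction to the equation for $w$ and discusses sharpness.

\section{Basic formulas}

Points of $\R^n\times\R^m$ are written $X=(x,y)$, and $\pi(X)=x$. Let $M$ be an oriented $n$-dimensional submanifold with orthonormal frames $\{e_i\}$ and $\{\nu_\alpha\}$ of its tangent and normal bundles. Let $A$ be the unit $n$-vector of $\R^n\times\{0\}$ and put
$$w=\langle e_1\wedge\cdots\wedge e_n,A\rangle .$$
If $M$ is minimal, with second fundamental form $B=(h_{\alpha,ij})$, then (\cite{fc}; \cite{j-x-y}, Lemma 2.1)
\begin{equation}\label{lw}
\De w=-|B|^2w+\sum_i\sum_{\alpha\ne\beta,\,j\ne k}h_{\alpha,ij}h_{\beta,ik}\langle e_{j\alpha,k\beta},A\rangle .
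\end{equation}
Here $e_{j\alpha,k\beta}$ is $e_1\wedge\cdots\wedge e_n$ with $\nu_\alpha,\nu_\beta$ in the places of $e_j,e_k$. The sum is empty for $m=1$. If the Gauss map has rank at most 2 and $w>0$, then (\ref{lw}) yields $\De\log w\le-|B|^2$ (\cite{j-x-y}, Proposition 3.1).

The sign of $w$ decides whether a submanifold is a graph.

\begin{lem}\label{graph}
Let $\G$ be the graph of a Lipschitz map $\varphi:\p\Om\to\R^m$, oriented like $\p\Om$. Let $T$ be a compactly supported integral current with $\p T=[\G]$. Suppose that $\spt T\setminus\G$ is a smooth submanifold on which $T$ has multiplicity one and $w>0$. Then $\spt T$ is the graph of a map $f\in C^0(\bar\Om)\cap C^\infty(\Om)$ with boundary values $\varphi$.
\end{lem}

\begin{proof}
The constancy theorem gives $\pi_\#T=[\Om]$. On $\spt T\setminus\G$ the map $\pi$ is an orientation preserving local diffeomorphism. Hence each point of $\Om$ has exactly one preimage in $\spt T$, and points outside $\bar\Om$ have none. Since $\pi$ is open on $\spt T\setminus\G$, no point of this set lies over $\p\Om$. So $\spt T$ is a compact graph over $\bar\Om$, and the claim follows.
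\end{proof}

For a $C^2$ function $\psi$ and an $n$-plane $P\subset\R^{n+m}$, let $\De_P\psi$ be the trace of $D^2\psi$ on $P$. We call $\psi$ \emph{$n$-convex} if $\De_P\psi\ge0$ for all $P$, and \emph{strictly $n$-convex} if the inequality is always strict. Such functions are subharmonic on every $n$-dimensional minimal submanifold. The next notion and the lemma after it are standard; compare White \cite{wh} and Savin \cite{sa}.

\begin{defi}
Let $\G\subset M$ be compact subsets of $\R^{n+m}$. We say that $M$ \emph{spans} $\G$ if no function that is strictly $n$-convex near a point $p\in M\setminus\G$ has a local maximum on $M$ at $p$.
\end{defi}

\begin{lem}\label{mp}
(a) If near each point of $M\setminus\G$ the set $M$ is the support of a stationary $n$-varifold, then $M$ spans $\G$.

(b) If $M_j$ spans $\G_j$, and $M_j\to M$, $\G_j\to\G$ in Hausdorff distance, then $M$ spans $\G$.

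(c) Let $M$ span $\G$, let $E\subset M$ be compact, and let $\psi$ be $n$-convex near $E$. Then $\max_E\psi$ is attained on $E\cap\G$ or on the boundary of $E$ relative to $M$.
\end{lem}

\begin{proof}
Suppose that a strictly $n$-convex $\psi$ has a local maximum on $M$ at $p\notin\G$. Subtracting $|X-p|^4$, we make the maximum strict.

In case (a), take $c<\psi(p)$ close to $\psi(p)$. Let $\theta$ be smooth and nondecreasing, with $\theta>0$ exactly on $(c,\infty)$. The field $\theta(\psi)D\psi$ has compact support in $M\cap B$ for a small ball $B$ about $p$. Its divergence on a plane $P$ is at least $\theta(\psi)\De_P\psi$, which is nonnegative on $B$ and positive near $p$. This contradicts stationarity.

In case (b), $\psi$ has local maxima on $M_j$ at points tending to $p$, which is again a contradiction.

For (c), apply the definition to $\psi+\ep|X|^2$ and let $\ep\to0$.
\end{proof}

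By (a), the graph over $\bar\Om$ of a solution of (\ref{dp}) spans the graph of $\varphi$.

\section{Height estimates}

In this section and the next, $n\ge3$ and $m\ge2$. Choose a ball that contains $\Om$ and whose boundary touches $\p\Om$. Take the point of contact as the origin, and write $x=(x',t)\in\R^{n-1}\times\R$, with the $t$-axis along the inner normal. Then $t>0$ on $\bar\Om\setminus\{0\}$. After a rotation of $x'$, in a neighborhood $U$ of $0$ the boundary is a graph
\begin{equation}\label{bd}
t=q(x')+o(|x'|^2),\qquad q(x')=\sum_{i=1}^{n-1}\kappa_ix_i^2,\qquad\kappa_i>0 .
\end{equation}
Fix $t_0>0$ such that $(0,t)\in\Om$ for $0<t\le t_0$.

Put $\kappa=\kappa_2+\cdots+\kappa_{n-1}$, which is positive because $n\ge3$. Let $\beta=143(\kappa_1+\kappa)$ and
\begin{equation}\label{mu}
N(x')=\big(q(x')+\beta x_1^2\big)^{1/2},\qquad
\mu(b)=\frac{\kappa_1+(1+b^2)\kappa}{\kappa_1+\beta+(1+b^2)\kappa}.
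\end{equation}
Then $\mu(0)=\frac1{144}$ and $\mu(b)\to1$ as $b\to\infty$. Fix $a>0$ with $\mu(a)\ge\frac34$. Let $\chi$ be the function that equals $a$ on $[0,2]$, vanishes on $[3,\infty)$, and is linear on $[2,3]$.

Let $\varphi_0\in C^0(\p\Om,\R^m)$ vanish near $0$. There is $\Lambda\ge1$ with
\begin{equation}\label{La}
|\varphi_0|\le\Lambda t\qquad\text{on }\p\Om .
\end{equation}
We use three parameters, chosen in the following order. First, $K$ is large, depending on $\Om,m,\Lambda$. Next, $r\le\frac14$ is so small that
$$t_*:=\frac{Kr}{4\Lambda}\le t_0,$$
and that the patch $\{x\in\p\Om\cap U:N(x')\le r\}$ is compact and $\varphi_0$ vanishes on it. Last, $\rho\le r^2/12$ is small. On the patch we define
\begin{equation}\label{data}
\varphi(x)=\Big(K\big(r-N(x')\big),\ \chi\big(N(x')/\rho\big)\,x_1,\ 0,\dots,0\Big),
\end{equation}
and elsewhere $\varphi=\varphi_0$. The first component is a narrow conical spike. The second tilts the cross-sections of the spike near its tip.

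Let $\G$ be the graph of $\varphi$, and $\G_0$ its part over the patch. Write $y=(y_1,z)$ with $z=(z_1,\dots,z_{m-1})$, and set
$$\xi=(x',t,z),\qquad s=r-y_1/K .$$
Below, $C,C_1,C_2$ denote constants depending only on $\Om$ and $m$. We have
\begin{equation}\label{G0}
s=N(x'),\qquad|\xi|\le C_1s,\qquad0\le t\le C_1s^2\qquad\text{on }\G_0 .
\end{equation}

For the rest of this section, $M\subset\bar\Om\times\R^m$ is any compact set spanning $\G$. Put
$$E=M\cap\{s\le r/2,\ t\le t_*\}.$$
We first separate $E$ from the remainder of $M$.

\begin{lem}\label{l1}
If $K\ge2C_1e^{32\Lambda}$, then $|\xi|\le t_*/2$ on $E$. The boundary of $E$ relative to $M$ lies in $\{s=r/2\}$, and $E\cap\G\subset\G_0$.
\end{lem}

\begin{proof}
Let $e$ be the unit vector of the $y_1$-axis, and
$$G(X)=\int_0^{Kr}\frac{d\sigma}{|X-\sigma e|}.$$
Since $\De_P(-|X|^{-1})\ge(n-3)|X|^{-3}\ge0$, the function $-G$ is $n$-convex away from the segment $[0,Kr]e$. It tends to $-\infty$ at this segment. On $\G_0$ we have $0\le y_1\le Kr$ and $|\xi|\le C_1r$, so
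$$G\ge\int_0^{Kr/2}\frac{d\sigma}{C_1r+\sigma}\ge32\Lambda\qquad\text{on }\G_0 .$$
Together with (\ref{La}), this shows that
$$\psi=y_1-\Lambda t-\frac{Kr}{32\Lambda}\,G$$
is nonpositive on $\G$. Applying Lemma \ref{mp}(c) to $M\cap\{G\le c\}$ for all large $c$, we get $\psi\le0$ on $M$.

On $E$ we have $y_1-\Lambda t\ge Kr/4$, and hence $G\ge8\Lambda$. Since $G\le Kr/|\xi|$, we obtain $|\xi|\le Kr/(8\Lambda)=t_*/2$. In particular $t<t_*$ on $E$, which gives the assertion on the relative boundary. Finally, $y_1\le\Lambda t$ on $\G\setminus\G_0$, so this set does not meet $E$.
\end{proof}

The remaining estimates use the hyperboloid functions (cf. \cite{h})
$$Q_\sigma=|\xi|^2-K^2(s-\sigma)^2 .$$
If $e^P$ is the projection of $e$ to $P$, then
\begin{equation}\label{Q}
\De_PQ_\sigma=2n-4|e^P|^2\ge2 .
\end{equation}
Note that $K\ge8C_1$. For $0<\sigma\le r/8$ put
$$E_\sigma=E\cap\{\sigma/2\le s\le2\sigma\}.$$

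\begin{lem}\label{l2}
(a) On $E\cap\{0<s\le r/4\}$ we have $|\xi|^2\le2C_1^2s^2$.

(b) Let $0<\sigma\le r/8$ and $\gamma,A_0,A_1\ge0$. Let $u$ be a $C^2$ function with $\De_Pu\ge-\gamma$ for all $P$, with $u\le A_0$ on $E_\sigma\cap\G$, and with $u\le A_1$ on $E_\sigma$. Then
\begin{equation}\label{slab}
u\le A_0+C\big(\gamma\sigma^2+A_1K^{-2}\big)\qquad\text{on }E\cap\{s=\sigma\}.
\end{equation}
\end{lem}

\begin{proof}
(a) Let $0<\sigma\le r/4$. On $E\cap\{s=r/2\}$, Lemma \ref{l1} gives $Q_\sigma\le(Kr/8)^2-(Kr/4)^2<0$. On $\G_0$,
$$Q_\sigma\le2C_1^2\sigma^2+(2C_1^2-K^2)(s-\sigma)^2\le2C_1^2\sigma^2 .$$
By Lemma \ref{mp}(c), $Q_\sigma\le2C_1^2\sigma^2$ on $E$. Now evaluate this where $s=\sigma$.

(b) By (a), $|\xi|^2\le8C_1^2\sigma^2\le K^2\sigma^2/8$ on $E_\sigma$. Hence $Q_\sigma\le-K^2\sigma^2/8$ on the two ends $s=\sigma/2$ and $s=2\sigma$ of $E_\sigma$. Put
$$\theta=\frac\gamma2+\frac{8A_1}{K^2\sigma^2}.$$
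By (\ref{Q}), the function $u+\theta Q_\sigma$ is $n$-convex. It is nonpositive on the two ends, and at most $A_0+8C_1^2\sigma^2\theta$ on $E_\sigma\cap\G$. So the latter bound holds throughout $E_\sigma$. Since $Q_\sigma\ge0$ where $s=\sigma$, we arrive at (\ref{slab}).
\end{proof}

Next we show that the height $t$ decays quadratically along the spike.

\begin{lem}\label{l3}
If $K$ is large, then $0\le t\le Cs^2$ on $E\cap\{0<s\le r^2\}$.
\end{lem}

\begin{proof}
Let $H(\sigma)$ be the maximum of $t$ on $E\cap\{s=\sigma\}$, or $0$ if this set is empty. Lemma \ref{l2}(a) gives $H(\sigma)\le C\sigma$ for $0<\sigma\le r/4$. Lemma \ref{l2}(b), with $u=t$ and $\gamma=0$, gives
$$H(\sigma)\le4C_1\sigma^2+CK^{-2}\sup_{[\sigma/2,2\sigma]}H\qquad(0<\sigma\le r/8).$$
For $\ep>0$ put $W(\sigma)=\sigma^2+\sigma^3r^{-2}+\ep$ and $S=\sup_{(0,r/4]}H/W<\infty$. On $[r/8,r/4]$ we have $H/W\le C$. Moreover, $W$ is increasing and $W(2\sigma)\le8W(\sigma)$. Therefore $S\le C+CK^{-2}S$, and $S\le C$ once $K$ is large. Letting $\ep\to0$, we get $H(\sigma)\le C(\sigma^2+\sigma^3r^{-2})$. The lemma follows.
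\end{proof}

We can now determine the leading term of $t$ on two cross-sections. To compensate for the unknown tangent plane we add a multiple of the squared distance from the expected one; a similar device appears in \cite{sa}.

\begin{pro}\label{height}
If $K$ is large and then $\rho$ is small, every point of $E\cap\{x'=0\}$ satisfies
$$s=\rho\ \Longrightarrow\ t\ge\tfrac58\rho^2,\qquad\qquad s=6\rho\ \Longrightarrow\ t\le\tfrac38\rho^2 .$$
The choice of $K$ and $\rho$ does not depend on $M$.
\end{pro}

\begin{proof}
Let $(\sigma,b)$ be either $(\rho,a)$ or $(6\rho,0)$. Then $2\sigma\le r^2$ and $\sigma\le r/8$, and $z_1=bx_1$ on $E_\sigma\cap\G$. Write $\mu=\mu(b)$ and put
$$\zeta=(t,\ z_1-bx_1,\ z_2,\dots,z_{m-1}),\qquad h=q(x')+\mu\big(s^2-N(x')^2\big).$$
The kernel of the linear map $\zeta$ is an $n$-plane $P_0$. By the definition (\ref{mu}) of $\mu$,
\begin{equation}\label{harm}
\De_{P_0}(q-\mu N^2)=2\Big(\frac{\kappa_1-\mu(\kappa_1+\beta)}{1+b^2}+(1-\mu)\kappa\Big)=0 .
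\end{equation}
Let $P$ be any $n$-plane, with orthonormal basis $\{v_i\}$. The orthogonal projections onto $P$ and $P_0$ satisfy
$$|\Pi_P-\Pi_{P_0}|^2=2\sum_i\operatorname{dist}(v_i,P_0)^2\le C\sum_i|\zeta(v_i)|^2\le C\De_P|\zeta|^2 .$$
Combining this with (\ref{harm}), we get
$$|\De_P(q-\mu N^2)|\le C\big(\De_P|\zeta|^2\big)^{1/2}\le K^{-1}+C_2K\De_P|\zeta|^2 .$$
Also $0\le\De_Ps^2\le2K^{-2}$. Hence the two functions
$$u_\pm=\pm(t-h)+C_2K|\zeta|^2$$
satisfy $\De_Pu_\pm\ge-3K^{-1}$.

By Lemmas \ref{l2}(a) and \ref{l3}, $u_\pm\le CK\sigma^2$ on $E_\sigma$. On $E_\sigma\cap\G$ we have $h=q$ and $|\zeta|=t\le C\sigma^2$. So by (\ref{bd}),
$$u_\pm\le\big(\omega(\rho)+CK\rho^2\big)\sigma^2\qquad\text{on }E_\sigma\cap\G,$$
where $\omega$ depends only on $\Om$ and $\omega(\rho)\to0$ as $\rho\to0$. Now (\ref{slab}) yields
$$|t-h|\le\big(\omega(\rho)+CK\rho^2+CK^{-1}\big)\sigma^2\qquad\text{on }E\cap\{s=\sigma\}.$$
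We choose $K$, and afterwards $\rho$, so that the right side is at most $\rho^2/8$. At $x'=0$ and $s=\sigma$ we have $h=\mu\sigma^2$. This is at least $\frac34\rho^2$ in the first case, and equals $\frac14\rho^2$ in the second.
\end{proof}

\section{Non-solvable cases}

A graph has to pass the cross-sections of the spike in their natural order, and Proposition \ref{height} forbids this. We keep the coordinates of \S 3.

\begin{thm}\label{t4}
Let $\varphi_0\in C^0(\p\Om,\R^m)$ be constant near $0$. There is a constant $L_0$ with the following property. For every $\ep>0$ there is a map $\eta:\p\Om\to\R^m$ with
$$\Lip\eta\le L_0,\qquad|\eta|\le\ep,\qquad\spt\eta\subset B_\ep(0),$$
such that no datum in some $C^0$-neighborhood of $\varphi_0+\eta$ is solvable.
\end{thm}

\begin{proof}
After a translation, $\varphi_0$ vanishes near $0$. Fix $K$ as in \S 3, define $\varphi$ by (\ref{data}), and put $\eta=\varphi-\varphi_0$. For small $r$ we have $\Lip\eta\le CK$, $|\eta|\le CKr$ and $\spt\eta\subset B_{Cr}(0)$. Since $K$ does not depend on $r$ and $\rho$, the three bounds hold with $L_0=CK$.

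Suppose that there are solutions $f_j$ with boundary values $\varphi_j\to\varphi$ uniformly. Their graphs $M_j$ are uniformly bounded, by Lemma \ref{mp}(c) applied to $|y|^2$. A subsequence converges in Hausdorff distance to a compact set $M\subset\bar\Om\times\R^m$. By Lemma \ref{mp}(b), $M$ spans $\G$. Thus the estimates of \S 3 apply to $M$.

Consider the continuous functions
$$s_j(t)=r-f^1_j(0,t)/K,\qquad0\le t\le t_* .$$
We have $s_j(0)\to0$. Moreover $s_j(t_*)>r/2$ for large $j$. Otherwise $E$ would contain a point with $t=t_*$, contrary to Lemma \ref{l1}. By the intermediate value theorem, there are $t_j'<t_j''<t_*$ with
$$s_j(t_j')=\rho,\qquad s_j(t_j'')=6\rho .$$
Passing to a subsequence, we obtain two points of $E\cap\{x'=0\}$, with $s=\rho$ and $s=6\rho$, whose heights satisfy $t'\le t''$. Proposition \ref{height} gives
$$\tfrac58\rho^2\le t'\le t''\le\tfrac38\rho^2,$$
a contradiction.
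\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\mathcal X$ be one of the spaces in the theorem. It embeds continuously in $C^0$, and Lipschitz maps are dense in it. A sequence of maps with bounded Lipschitz constants tends to $0$ in $\mathcal X$ if their suprema and the diameters of their supports tend to $0$.

Let $\varphi_0$ be Lipschitz. Let $\theta_\delta$ be a cut-off function that equals 1 on $B_\delta(0)$, vanishes outside $B_{2\delta}(0)$, and has $\Lip\theta_\delta\le1/\delta$. By the preceding remark,
$$\varphi_0-\theta_\delta\big(\varphi_0-\varphi_0(0)\big)\to\varphi_0\quad\text{in }\mathcal X\text{ as }\delta\to0 .$$
So the data that are constant near $0$ are dense in $\mathcal X$. By Theorem \ref{t4} and the same remark, each of them is a limit in $\mathcal X$ of interior points of the non-solvable set.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Apply Theorem \ref{t4} to $\varphi_0=0$, with $\ep/2$ in place of $\ep$. Extend $\eta$ to an $L_0$-Lipschitz map on $\R^n$ and mollify it. Then approximate the result by a polynomial map, in $C^1$ on a ball containing $\bar\Om$. This gives polynomial maps with Lipschitz constant at most $L_0+1$ on $\p\Om$ that are as close to $\eta$ in $C^0$ as we wish.
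\end{proof}

In conjunction with the theorems of Rad\'o and of Jenkins and Serrin, we obtain a dichotomy.

\begin{cor}
Let $\Om\subset\R^n$ be a bounded convex $C^2$ domain. If $n=2$ or $m=1$, all continuous data are solvable. If $n\ge3$ and $m\ge2$, the non-solvable data contain an open dense subset of $C^0(\p\Om,\R^m)$.
\end{cor}

\section{Small Lipschitz cases}

Now let $n\ge2$ and $m\ge1$. We shall show that $w>0$ on an area-minimizing current with the given boundary. One cannot expect a positive lower bound, since even harmonic extensions of Lipschitz data may have unbounded gradient. Instead we compare $w$, at each scale, with the size of a harmonic height function.

Let $\omega_n$ be the volume of the unit $n$-ball. We use the following known facts.

(F1) (\cite{si}, \S 34) Every compactly supported integral cycle bounds a mass-minimizing integral current, supported in its convex hull. A sequence of minimizing currents whose masses and boundary masses are locally bounded subconverges to a minimizing current, and the mass measures converge as well. Away from the boundaries, the supports converge locally in Hausdorff distance.

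(F2) (\cite{a1}) There is $\delta=\delta(n,m)>0$ such that a nonzero stationary integral $n$-varifold in $\R^{n+m}$ is a plane of multiplicity one if its mass in $B_R(0)$ is at most $(1+2\delta)\omega_nR^n$ for arbitrarily large $R$. If the limit in (F1) is a piece of a plane with multiplicity one, the convergence is smooth and has multiplicity one on compact subsets of its interior.

(F3) (\cite{a2}, \S 3.2) Let $V$ be an integral $n$-varifold of locally finite mass which is stationary off an $(n-1)$-plane $\ell$. Then the sum of $V$ and its reflection through $\ell$ is stationary in $\R^{n+m}$.

\begin{proof}[Proof of Theorem \ref{t3}]
Let $\varphi_j$ be any sequence with $\Lip\varphi_j\to0$. After translations, $\varphi_j\to0$ uniformly. Let $\G_j$ be the graph of $\varphi_j$, let $T_j$ be a minimizing current with $\p T_j=[\G_j]$, and put $M_j=\spt T_j$. Call a point of $M_j\setminus\G_j$ \emph{bad} unless $T_j$ is smooth near it, with multiplicity one and $w>0$. By Lemma \ref{graph}, it suffices to show that there are no bad points for large $j$. Suppose that, along a subsequence, $X_j\in M_j$ is bad. We pass to further subsequences without comment.

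Comparison with the graph of a Lipschitz extension of $\varphi_j$ bounds the mass of $T_j$. Any limit of the $T_j$ is compactly supported in $\R^n\times\{0\}$ and has boundary $\p[\Om]$. So by (F1),
\begin{equation}\label{conv}
T_j\to[\Om\times\{0\}],\qquad M_j\to\bar\Om\times\{0\},
\end{equation}
with convergence of the mass measures. By (F2), $d_j=\operatorname{dist}(X_j,\G_j)\to0$.

Choose a point of $\G_j$ nearest to $X_j$ as the origin. Use positively oriented coordinates $x=(x',t)$, with the $t$-axis along the inner normal of $\p\Om$ at that point. Then $|t|\le C|x|^2$ on $\G_j$. Fix $r_0>0$, depending only on $\Om$ and $\delta$, such that for $r\le r_0$
$$|\Om\cap B_r|\le\tfrac{1+\delta}2\,\omega_nr^n,\qquad\max_{\bar\Om\cap\bar B_r}t=r,\qquad\min_{\bar\Om\cap\bar B_r}t\ge-\tfrac r2 .$$
Put $r_k=2^{-k}r_0$, and let $b_j(k)$ be the maximum of $t$ on $M_j\cap\bar B_{r_k}$. We call $k$ \emph{good} for $j$ if
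\begin{enumerate}
\item[(i)] $\|T_j\|(B_{r_k})\le(\frac12+\delta)\,\omega_nr_k^n$;
\item[(ii)] $b_j(k+1)\ge\frac13b_j(k)>0$;
\item[(iii)] $|t|\le b_j(k)$ on $M_j\cap\bar B_{r_k}$.
\end{enumerate}
By (\ref{conv}), each fixed $k$ is good for all large $j$, and $b_j(0)\to r_0$.

\medskip
\noindent\emph{Claim.} Suppose that $k_j\to\infty$ and that all $k<k_j$ are good for $j$. Dilate by the factor $1/r_{k_j}$, and let $u_j$ be the function $t/b_j(k_j)$ expressed in the dilated coordinates. Then $T_j$ subconverges to a half-plane
$$\mathcal H=\{x'+\tau v:\ x'\in\ell,\ \tau\ge0\}$$
of multiplicity one, where $\ell$ is the $x'$-plane and $v\perp\ell$ is a unit vector. Moreover, with $\tau=\langle X,v\rangle$, we have $u_j-\tau\to0$ on $M_j$, uniformly on bounded sets and smoothly away from $\ell$.

\medskip
To prove this, note that the dilated $\G_j$ converge to $\ell$ as Lipschitz graphs. By (i) and (F1) we get a minimizing limit $T$ with $\p T=[\ell]$ and
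$$\|T\|(B_R)\le(\tfrac12+\delta)\,\omega_nR^n\qquad\text{for }R=2^ir_{k_j}/r_{k_j}=2^i,\ i\ge1 .$$
By (F3) and (F2), the varifold of $T$ and its reflection add up to a plane of multiplicity one containing $\ell$. The constancy theorem then shows that $T$ is a half-plane $\mathcal H$ of multiplicity one. Its boundary orientation is that of $\p\Om$, so $dx_1\wedge\cdots\wedge dx_{n-1}\wedge d\tau=1$ on $\mathcal H$.

By (ii) and (iii),
\begin{equation}\label{gr}
|u_j|\le3^i\qquad\text{on }M_j\cap\bar B_{2^i},\quad1\le i\le k_j .
\end{equation}
Also $b_j(k_j)\ge3^{-k_j}b_j(0)$. Hence $|u_j|\le CR^2(3/4)^{k_j}\to0$ on $\G_j\cap B_R$ for each $R$. The $u_j$ are linear functions, so they are harmonic on the regular part of $M_j$. By (F2) they subconverge smoothly, away from $\ell$, to a harmonic function $u$ on $\mathcal H\setminus\ell$.

We next control $u_j$ near $\ell$. Write $X=x'+X^\perp$ with $X^\perp\perp\ell$. For $c\in\ell$ with $|c|\le R$ put
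$$\psi=|x'-c|^2+(n+1)\tau-n|X^\perp|^2 .$$
Since $\dim\ell=n-1$, we have $\De_P\psi\le2(n-1)-2n<0$ for all $P$. On
$$F_j=M_j\cap\{|x'-c|\le1,\ |X^\perp|\le1\}$$
we have $|X^\perp|=\tau+o(1)$, and therefore $\psi\ge|x'-c|^2+\tau-o(1)$. Thus $\psi\ge1-o(1)$ on the relative boundary of $F_j$, and $\psi\ge-o(1)$ on $F_j\cap\G_j$. By (\ref{gr}) and Lemma \ref{mp},
$$\pm u_j\le C_R\,\psi+o(1)\qquad\text{on }F_j,$$
uniformly in $c$. Taking $c=x'$, we find $|u_j|\le(n+1)C_R\,\tau+o(1)$ at the points of $M_j$ with $|x'|\le R$ and $|X^\perp|\le1$.

It follows that $u$ extends continuously by zero to $\ell$, and that the convergence is uniform on bounded sets. By (\ref{gr}), $u$ grows at most like $|X|^{\log_23}$, and $\log_23<2$. So its odd reflection is a linear function, that is, $u$ is a multiple of $\tau$. Since the maximum of $u_j$ on $M_j\cap\bar B_1$ is 1, we conclude that $u=\tau$. This proves the claim.

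\medskip
In the situation of the claim, $k_j$ is itself good for large $j$ in the subsequence. Indeed, the mass ratio in (i) tends to $\frac12$, the quotient $b_j(k_j+1)/b_j(k_j)$ tends to $\frac12$, and the minimum of $u_j$ on $M_j\cap\bar B_1$ tends to $0$. Applying this to the first index that is not good, we see that for large $j$ every $k$ is good.

Finally, choose $k_j$ with $r_{k_j+1}<d_j\le r_{k_j}$ and apply the claim once more. The dilated points $X_j$ subconverge to a point of $\mathcal H$ at distance at least $\frac12$ from $\ell$. Near this point $T_j$ is smooth, with multiplicity one. Evaluating forms on the oriented unit tangent $n$-vector, we get there
$$\frac{r_{k_j}}{b_j(k_j)}\,w=dx_1\wedge\cdots\wedge dx_{n-1}\wedge du_j\longrightarrow1 .$$
So $X_j$ is not bad for large $j$. This contradiction completes the proof.
\end{proof}

\section{Discussions}

We first explain how the data (\ref{data}) relate to the equation for $w$. This explanation is not used in the proofs.

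Suppose that a minimal submanifold is written locally as a graph over $(x',y_1)$, with values $(t,z)$. Denote $\p/\p y_1$ by a dot. Up to a nonvanishing factor, $w$ equals $\dot t$. Differentiating the equation $g^{ij}t_{ij}=0$ gives the counterpart of (\ref{lw}):
\begin{equation}\label{dt}
g^{ij}\dot t_{ij}-2g^{ik}g^{jl}t_{ij}t_l\,\dot t_k=2g^{ik}g^{jl}t_{ij}\langle\dot z_k,z_l\rangle .
\end{equation}
For $m=1$ the right side is absent, and the minimum principle preserves the sign of $w$.

In the spike of \S 3, the submanifold is close to a slowly varying family of cylinders in the $y_1$-direction. Their cross-sections are approximately
$$z_1=bx_1,\qquad t=q(x')+\mu(b)\big(s^2-N(x')^2\big).$$
For $n=3$, a cylinder over a surface has Gauss map of rank at most 2, as in \cite{j-x-y}. When $b$ varies with $y_1$, the rank rises to 3. By (\ref{harm}), the right side of (\ref{dt}) is then, to leading order,
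$$-\frac{4b\,\dot b\,\big(1-\mu(b)\big)\,\kappa}{1+b^2}.$$
Its sign can be prescribed through $\dot b$. Proposition \ref{height} records the integrated effect of this source. For $n=2$ we would have $\kappa=0$ and $\mu$ independent of $b$, in agreement with Rad\'o's theorem.

Theorems \ref{t2} and \ref{t3} place the threshold for solvability at the Lipschitz scale. Let $L_*(\Om,m)$ be the supremum of all $L$ for which every datum with Lipschitz constant at most $L$ and sufficiently small oscillation is solvable. We have proved that
$$0<L_*(\Om,m)<\infty\qquad\text{whenever }n\ge3,\ m\ge2,$$
even if $\Om$ is a ball. For a ball with $n=2$ or $m=1$, on the other hand, $L_*=\infty$. Our arguments do not determine the value of $L_*$.

\end{document}
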